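\documentclass[10pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\C}{\mathbb C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\tG}{\widetilde G}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Igs}{Igs}
\DeclareMathOperator{\Lie}{Lie}

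\title{$p$-adic representations of K3 surfaces over $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K3 surfaces, $p$-adic representations, semistable representations, Shimura varieties}
\subjclass[2020]{11F80, 14J28, 11G18}

\begin{document}

\begin{abstract}
For every prime $p$, we determine which Galois representations of a $p$-adic field become isomorphic, over a finite extension, to the $p$-adic cohomology $H^2(X_{\overline{\Q}_p},\Z_p(1))$ of a K3 surface. The answer is given in terms of the filtered $(\varphi,N)$-module of the representation and covers all reduction types.
\end{abstract}

\maketitle

\section{Introduction}

Let $K/\Q_p$ be a finite extension and $X/K$ a projective K3 surface. The group $G_K$ acts by isometries on
$$T_p(X):=H^2(X_{\overline{\Q}_p},\Z_p(1)),$$
which as a quadratic module is $\Lambda\otimes\Z_p$, where $\Lambda$ is the even unimodular lattice of signature $(3,19)$. We ask which actions of $G_K$ on $\Lambda\otimes \Z_p$ are obtained in this way.

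For elliptic curves over $\Q_p$, the corresponding problem was solved by Volkov~\cite{Vol01} when $p\geq5$, by Bosco~\cite{Bos} when $p=3$, and by Castro-Moreno and Freitas~\cite{CF} when $p=2$. Volkov~\cite{Vol05} also treated abelian varieties over $\Q_p$ with tame potentially good reduction. For K3 surfaces, two neighbouring problems have been studied, both up to a finite extension of the ground field. Over finite fields, Taelman~\cite{Tae} described the possible zeta functions assuming a form of semistable reduction, and Ito~\cite{Ito} removed this assumption in large characteristic. Over number fields, Baldi~\cite{Bal} and Klevdal~\cite{Kle} gave criteria for a system of representations to come from a K3 surface; these depend on the Hodge, Tate and Fontaine--Mazur conjectures.

In this paper we solve the problem over $p$-adic fields. We also allow a finite extension, but we need no conjecture and no restriction on $p$. Two features distinguish this case from that of finite fields. First, a $p$-adic representation has continuous parameters, recorded by its Hodge filtration, so that surfaces with complex multiplication account for very few of the representations. Second, the surface may degenerate.

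If a representation $V$ is semistable over a field $L$ with residue field $\F_q$, $q=p^f$, we write $D=D_{st,L}(V)$ for its filtered $(\varphi,N)$-module and $\Phi=\varphi^f$. We prove the following.

\begin{theorem}\label{T:main}
Let $T$ be the quadratic module $\Lambda\otimes\Z_p$ with a continuous action of $G_K$ by isometries, and let $V=T\otimes\Q_p$. There is a K3 surface $X$ over a finite extension $K'/K$ and a $G_{K'}$-equivariant isometry $T\simeq T_p(X)$ if and only if the following hold for some finite extension $L/K$.
\begin{enumerate}[\rm(i)]
\item $V|_{G_L}$ is semistable, with Hodge--Tate weights $-1,0,1$ of multiplicities $1,20,1$.
\item $V^{G_L}$ contains a vector $h$ with $h^2\neq0$.
\item $\Phi$ is semisimple and its characteristic polynomial lies in $\Z[1/p][x]$.
\item $D$ is pure of weight $0$. That is, $D=\bigoplus_{w\in\Z}D_w$, where all complex conjugates of the eigenvalues of $\Phi$ on $D_w$ have absolute value $q^{w/2}$, and $N^w:D_w\to D_{-w}$ is bijective for $w\geq0$.
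\end{enumerate}
For $L$ large enough, such a representation is of one of the four types in Table~\ref{Ta:main}.
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|c|}
\hline
Type & Monodromy & Characteristic polynomial of $\Phi$ & $I$ & $I^\perp/I$\\
\hline
Supersingular & $N=0$ & $(x-1)^{22}$ & --- & ---\\
\hline
Height $r$ & $N=0$ & $(x-1)^{22-2d}\,Q(x)^e$ & slope $-1/r$ & unramified\\
\hline
II & $N\neq0=N^2$ & $(x-1)^{18}(x^2-ax+q)(x^2-aq^{-1}x+q^{-1})$ & $V_p(E)$ & trivial\\
\hline
III & $N^2\neq0$ & $(x-1)^{20}(x-q)(x-q^{-1})$ & $\Q_p(1)$ & trivial\\
\hline
\end{tabular}
\caption{The representations of K3 surfaces over a large $p$-adic field. Here $I\subset V$ is a totally isotropic subrepresentation, $Q$ is irreducible with $e\deg Q=2d\leq20$, and $E$ is an elliptic curve with good reduction and trace of Frobenius $a$.}
\label{Ta:main}
\end{table}

In particular, geometry imposes no condition on the Hodge filtration beyond (i) and (ii). The extension $K'/K$ cannot be omitted (Remark~\ref{R:extension}), and we do not bound its degree.

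In \S2 we recall the Fontaine functor and the representation attached to a point of the period domain. In \S3 we show that (i)--(iv) are necessary and separate the four types. In \S4 we show that when $N=0$ the quadratic $\varphi$-module $D$, without its filtration, comes from a point with complex multiplication. This adapts Taelman's construction, with the additional requirement that the hermitian forms at the places above $p$ are prescribed. In \S5 we put the representations with $N\neq0$ in a normal form. The surfaces are constructed in \S6. There we change the filtration by means of the Igusa stack of Daniels, van Hoften, Kim and Zhang~\cite{DHKZ} when $N=0$, and we uniformize $1$-motives at the boundary of the period domain when $N\neq0$. No integral model of a K3 surface is used.

\section{Background}

\subsection{Notation}
We fix an isomorphism $\overline{\Q}_p\simeq\C$ and use it to identify the two fields, and to identify $\Z_p(1)$ with $\Z_p$ as a group. Every complex variety thus has a model over a finite extension of $\Q_p$. The valuation $v_p$ is normalized by $v_p(p)=1$.

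The letter $L$ denotes a finite extension of $\Q_p$, which we enlarge whenever convenient. Its residue field is $\F_q$ and its maximal unramified subfield is $L_0$. A \emph{quadratic representation} is a $p$-adic representation with an invariant nondegenerate symmetric bilinear form. We write $V\sim V'$ if two quadratic representations are equivariantly isometric over some $L$.

For a rational vector space $M$ and a prime $\ell$ we put $M_\ell=M\otimes\Q_\ell$, and we put $\Lambda_\ell=\Lambda\otimes\Q_\ell$. The space $\Lambda_\ell$ is hyperbolic for every $\ell$.

\subsection{Fontaine functors}
We use the covariant functor $D(V)=(B_{st}\otimes V)^{G_L}$. Thus $\varphi=p^{-1}$ on a basis of $D(\Q_p(1))$, and the filtration of this module jumps at $-1$. The operator $\Phi$ is $L_0$-linear, and enlarging $L$ replaces it by a power. If $V$ is semistable, every $(\varphi,N)$-submodule $D'\subset D(V)$ satisfies $t_H(D')\leq t_N(D')$, where the Hodge number $t_H$ and the Newton number $t_N$ are integers. If equality holds, then $D'=D(V')$ for a subrepresentation $V'$. A semistable representation whose Hodge--Tate weights are all zero is unramified, and then $\Phi$ is induced by the geometric Frobenius.

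\begin{lemma}\label{L:isocrystal}
Two $\varphi$-modules over $L_0$ on which $\Phi$ is semisimple are isomorphic if the characteristic polynomials of $\Phi$ agree.
\end{lemma}
\begin{proof}
For a monic irreducible $m\in\Q_p[x]$ other than $x$, the ring $L_0[\varphi]/m(\Phi)$ is a cyclic algebra over the field $\Q_p[x]/(m)$. A module over it is therefore determined by its dimension.
\end{proof}

\subsection{K3 surfaces and period points}\label{SS:period}
Let $h_0\in\Lambda_\Q$ satisfy $h_0^2>0$ and let $M=h_0^\perp$, a space of signature $(2,19)$. Put $G=\SO(M)$ and $\tG=\GSpin(M)$. Let $\cD$ be the set of isotropic lines $\C\omega\subset M_\C$ with $(\omega,\bar\omega)>0$. A point $y\in\cD$ defines a Hodge structure of weight $0$ on $\Lambda_\Q$ in which $\omega$ has type $(1,-1)$ and $\{\omega,\bar\omega\}^\perp$ has type $(0,0)$.

The pair $(\tG,\cD)$ is a Shimura datum of Hodge type with reflex field $\Q$. A faithful symplectic representation is the Clifford algebra $H$ of $M$, and $M$ is a direct summand of the representation $\End(H)$. Each $y$ gives a Kuga--Satake abelian variety $A_y$ with $H_1(A_y,\Q)=H$. For $L$ large, $G_L$ acts on $V_p(A_y)=H_p$ through a homomorphism $\tilde\rho_y:G_L\to\tG(\Q_p)$. Let $\rho_y$ be its image in $G(\Q_p)$, and let $V_y$ be the space $\Lambda_p$ with $G_L$ acting trivially on $h_0$ and by $\rho_y$ on $M_p$. We call $y$, together with the choice of $h_0$, a \emph{period point}.

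\begin{lemma}\label{L:period}
Let $T$ and $V$ be as in Theorem~\ref{T:main}. Then $T$ is isometric over some $L$ to $T_p(X)$ for a K3 surface $X/L$ if and only if $V\sim V_y$ for some period point $y$.
\end{lemma}
\begin{proof}
The motive of a projective K3 surface lies in the category generated by abelian varieties, where all Hodge classes are motivated~\cite{And}; see also~\cite{Del72}. Motivated classes are fixed by an open subgroup of the Galois group. Hence any Hodge isometry $H^2(X(\C),\Q(1))\simeq(\Lambda_\Q,y)$ induces an isometry $T_p(X)\otimes\Q_p\simeq V_y$ that is equivariant over some $L$. Taking for $h_0$ an ample class proves one implication.

Conversely, identify $V$ with $V_y$. Let $\Lambda'\subset\Lambda_\Q$ be the lattice whose completion is $T$ at $p$ and $\Lambda\otimes\Z_\ell$ at $\ell\neq p$. It is even and unimodular of signature $(3,19)$. By the surjectivity of the period map, $(\Lambda',y)$ is the Hodge structure of a complex K3 surface $X$, and $X$ is projective because $h_0$ is a rational Hodge class of positive square~\cite{Huy}. A model of $X$ over a large $L$ has the required property.
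\end{proof}

\subsection{Complex multiplication}\label{SS:CM}
Let $F'$ be a CM field with maximal totally real subfield $F'_0$. For $\lambda\in F_0'^\times$, let $W_\lambda$ be the space $F'$ with the form $\Tr_{F'/\Q}(\lambda x\bar x')$. Let $\varepsilon:F'\to\C=\overline{\Q}_p$ be an embedding and $v$ the $p$-adic place that it defines. Suppose that $\lambda$ is positive at $\varepsilon|_{F'_0}$ and negative at the other real places, and that $W_\lambda$ is isometrically embedded in $M$. There is then a unique $y\in\cD$ for which the $\varepsilon$-eigenline in $W_\lambda\otimes\C$ has type $(-1,1)$. We call it a \emph{CM point}.

\begin{lemma}\label{L:CM}
For $L$ large, $A_y$ has good reduction, and $G_L$ acts trivially on $W_{\lambda,p}^\perp$ and $F'$-linearly on $W_{\lambda,p}=\prod_{w|p}F'_w$. The filtration jump $-1$ occurs in $D(F'_v)$ and the jump $1$ in $D(F'_{\bar v})$. On $D(W_{\lambda,p})$ the operator $\Phi$ is multiplication by an element $\pi\in F'$ which is a unit away from $p$ and satisfies $\pi\bar\pi=1$.
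\end{lemma}
\begin{proof}
The Mumford--Tate group of $A_y$ is a torus, and its image in $G$ lies in the norm one torus of $F'/F'_0$. So $A_y$ has complex multiplication and potentially good reduction. The torus lies in the unit group of $\End(A_y)\otimes\Q$, hence acts compatibly on all realizations of $A_y$, and its Hodge cocharacter splits the Hodge filtration. For $L$ large it contains the images of $G_L$ on all Tate modules. The Frobenius endomorphism of the reduction lifts to $\End(A_y)\otimes\Q$, and is therefore a rational point of the torus. It acts invertibly on $T_\ell(A_y)$ for $\ell\neq p$, and it induces $\Phi^{-1}$ on $D(H_p)$. We take for $\pi$ the image of its inverse in $G(\Q)$.
\end{proof}

\section{Setup}

\begin{defn}
A quadratic representation $V$ of $G_L$ satisfies condition ${\bf(K)}$ if its underlying quadratic space is isometric to $\Lambda_p$ and it has properties {\rm(i)--(iv)} of Theorem~\ref{T:main}.
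\end{defn}

Condition ${\bf(K)}$ is preserved when $L$ is enlarged.

\begin{proposition}\label{P:necessary}
Let $X/K$ be a K3 surface. Then $V=T_p(X)\otimes\Q_p$ satisfies ${\bf(K)}$ for $L$ large.
\end{proposition}
\begin{proof}
By Lemma~\ref{L:period} we may assume that $V=V_y$, and also that $A_y$ is semistable over $L$. Then $V$ is semistable, its weights are given by the Hodge numbers of $X$, and an ample class gives (ii).

The module $D(H_p)$ is pure of weight $-1$, and its graded pieces come from the toric and abelian parts of the reduction of $A_y$; see~\cite{CI}. The operator $\Phi$ is semisimple on each piece and different pieces share no eigenvalue, so $\Phi$ is semisimple on $D(H_p)$. Purity and semisimplicity pass to $\End(H_p)$ and to its summand $M_p$. It also follows that the eigenvalues of $\Phi$ on $D(V)$ are quotients of Weil numbers, hence integral over $\Z[1/p]$.

Finally, by Ochiai~\cite{Och}, the alternating sum of the traces of $\Phi^m$, $m\geq1$, on the modules $D(H^i(X_{\overline{\Q}_p},\Q_p))$ is rational. Since $H^1=H^3=0$ and $H^0,H^4$ are Tate twists, the characteristic polynomial of $\Phi$ on $D(V)$ has rational coefficients. This proves (iii).
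\end{proof}

For the rest of the paper, $V$ satisfies ${\bf(K)}$, $D=D(V)$, and $h$ is a vector as in (ii).

\begin{lemma}\label{L:sub}
Let $D'\subset D$ be a totally isotropic $(\varphi,N)$-submodule with $t_N(D')<0$. Then $t_N(D')=-1$ and $D'=D(I)$ for a totally isotropic subrepresentation $I\subset V$. The filtration of $D'$ has the jump $-1$ once and all other jumps equal to $0$, and $I^\perp/I$ is unramified.
\end{lemma}
\begin{proof}
By (i) we have $-1\leq t_H(D')\leq t_N(D')\leq-1$. This gives $I$ and the jumps of $D'$. The jump $1$ then occurs in $V/I^\perp\simeq I^\vee$, so all weights of $I^\perp/I$ vanish.
\end{proof}

\begin{lemma}\label{L:types}
If $N\neq0$, then for $L$ large $V$ has a totally isotropic subrepresentation $I\subset h^\perp$ such that $G_L$ acts trivially on $I^\perp/I$, and one of the following holds.
\begin{itemize}
\item Type II: $\dim I=2$, $D(I)=D_{-1}$ and $N^2=0$.
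\item Type III: $I\simeq\Q_p(1)$, $D(I)=D_{-2}$ and $N^2\neq0$.
\end{itemize}
\end{lemma}
\begin{proof}
The characteristic polynomial of $\Phi$ on $D_w$ lies in $\Z[1/p][x]$, because conjugate eigenvalues have the same weight. Hence $D_w$ is $\varphi$-stable and $\det(\Phi|D_w)=\pm q^{w\dim D_w/2}$, so that $t_N(D_w)=w\dim D_w/2$. The form pairs $D_w$ with $D_{-w}$, and $N D_w\subset D_{w-2}$. As $N\neq0$, the submodule $D'=\bigoplus_{w<0}D_w$ is nonzero, and Lemma~\ref{L:sub} applies to it. We obtain $\sum_{w<0}|w|\dim D_w=2$, so either $D'=D_{-1}$ has dimension $2$ or $D'=D_{-2}$ has dimension $1$. The claims on $N^2$ follow from (iv), and $I\subset h^\perp$ because $h$ has weight $0$. In the second case $\Phi=\pm q^{-1}$ on $D'$, so $I$ is a twist of $\Q_p(1)$ by a character of order at most $2$.

The eigenvalues of $\Phi$ on $D_0\simeq D(I^\perp/I)$ are $p$-adic units, hence algebraic integers all of whose conjugates have absolute value $1$. They are roots of unity, and $\Phi$ is semisimple, so $G_L$ has finite image on $I^\perp/I$.
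\end{proof}

If $N=0$, then $V$ is crystalline and $D=D_0$ by (iv). We say that $V$ is \emph{supersingular} if all slopes of $D$ are zero, and of \emph{finite height} otherwise.

\section{Crystalline representations}

\subsection{Finite height}
Write $D=D^{-}\oplus D^0\oplus D^{+}$ according to the sign of the slope. The modules $D^\pm$ are nonzero, totally isotropic, dual to each other and orthogonal to $D^0$. By Lemma~\ref{L:sub} we have $D^-=D(I)$ and $t_N(D^-)=-1$. Therefore $D^-$ is a simple $\varphi$-module, of rank $r$ and slope $-1/r$ for some $r\geq1$. The representation $Z=I^\perp/I$ is unramified, and $D(Z)\simeq D^0$.

The next lemma is the argument of~\cite[Theorem 1]{Tae}.

\begin{lemma}\label{L:poly}
For $L$ large, $\Phi$ has characteristic polynomial $(x-1)^{22-2d}Q^e$, where $2d\leq20$ and $Q\in\Q[x]$ is irreducible. If $\alpha$ is a root of $Q$, then $F=\Q(\alpha)$ is a CM field and $\alpha\bar\alpha=1$. There is a single place $v$ of $F$ at which $\alpha$ is not integral. It lies above $p$, and $r=e[F_v:\Q_p]$.
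\end{lemma}
\begin{proof}
Enlarge $L$ so that $1$ is the only root of unity among the eigenvalues. Any irreducible factor other than $x-1$ has a root of negative $p$-adic valuation, since otherwise its roots would be algebraic integers of absolute value $1$. As $D^-$ is simple, the minimal polynomial over $\Q_p$ of $\Phi|D^-$ is irreducible. Hence there is only one such factor $Q$, and it has only one irreducible factor over $\Q_p$ with roots of negative valuation. This gives $v$ and the formula for $r$. Every complex embedding sends $\alpha^{-1}$ to the conjugate of $\alpha$, and $\alpha\neq\pm1$, so $F$ is CM. Its degree is even, and $1$ is an eigenvalue because of $h$, so $e\deg Q=2d\leq20$.
\end{proof}

Note that $v\neq\bar v$. Let $F_u$ be the product of the $F_w$ over the places $w|p$ other than $v,\bar v$. We have an orthogonal decomposition $Z=Z_1\oplus Z_Q$, where $Z_1$ is trivial and $Z_Q$ is a free $F_u$-module of rank $e$ on which the geometric Frobenius acts as $\alpha$. Since Frobenius is an isometry, the form on $Z_Q$ is the trace of a hermitian form over $F_u$.

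Let $F_0$ be the maximal totally real subfield of $F$. By weak approximation there is a totally real extension $F_0'/F_0$ of degree $e$ in which the place below $v$ is inert and all other places above $p$ split completely. Put $F'=FF'_0$, a CM field of degree $2d$. We write $v$ also for its unique place above $v$, and choose an embedding $\varepsilon$ of $F'$ that defines $v$. Then
$$F'\otimes\Q_p=F'_v\times F'_{\bar v}\times F_u^{\,e},\qquad [F'_v:\Q_p]=r.$$

\begin{lemma}\label{L:lambda}
There is an element $\lambda\in F_0'^\times$ such that:
\begin{enumerate}[\rm(a)]
\item $\lambda$ is positive at $\varepsilon|_{F'_0}$ and negative at the other real places;
\item the summand $F_u^{\,e}$ of $W_{\lambda,p}$ is $F_u$-linearly isometric to $Z_Q$;
\item $W_\lambda$ embeds isometrically in $\Lambda_\Q$.
\end{enumerate}
The orthogonal complement $W'$ of $W_\lambda$ in $\Lambda_\Q$ then satisfies $W'_p\simeq Z_1$.
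\end{lemma}
\begin{proof}
The hermitian form on $F_u^{\,e}$ is diagonal, and its entries are components of $\lambda$. The hermitian form on $Z_Q$ can be diagonalized, and its entries matter only modulo the open subgroup of norms. Weak approximation therefore gives $\lambda$ satisfying (a) and (b). Since $F'_v\oplus F'_{\bar v}$ is hyperbolic of dimension $2r$, we get
\begin{equation}\label{E:atp}
W_{\lambda,p}\oplus Z_1\simeq (F'_v\oplus F'_{\bar v})\oplus I^\perp/I\simeq V\simeq\Lambda_p
\end{equation}
as quadratic spaces. Granting (c), the last assertion follows by Witt cancellation.

By the Hasse--Minkowski theorem, (c) can be checked locally. It holds at infinity by (a) and at $p$ by~\eqref{E:atp}. At another prime $\ell$, the space $W_{\lambda,\ell}$ embeds in the hyperbolic space $\Lambda_\ell$ if and only if its anisotropic kernel has dimension at most $22-2d$. This is automatic for $2d\leq18$.

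Assume that $2d=20$, and let $\Sigma$ be the finite set of primes at which there is no embedding. The signed discriminant $\delta$ of $W_\lambda$ does not depend on $\lambda$, and $\ell\in\Sigma$ if and only if $\delta$ is a square in $\Q_\ell$ and the Clifford invariant of $W_{\lambda,\ell}$ is nontrivial. If $\delta$ is a square in $\Q$, then $|\Sigma|$ is even by reciprocity, since the signature $2-18$ is divisible by $8$. If $|\Sigma|$ is odd, we may thus add to $\Sigma$ a prime $\ell_0\neq p$ at which $\delta$ is not a square. Now $|\Sigma|$ is even and $W_{\lambda,\ell}$ is not hyperbolic for any $\ell\in\Sigma$. So above each $\ell\in\Sigma$ we can choose one place of $F'_0$ that does not split in $F'$.

By class field theory there is $c\in F_0'^\times$ that fails to be a local norm from $F'$ exactly at the chosen places. The Clifford invariants of $W_{c\lambda}$ and $W_\lambda$ differ by the corestriction to $\Q$ of the quaternion algebra $(F'/F'_0,c)$; see~\cite{BCM,Bay}. Corestriction preserves local invariants, so they differ exactly at $\Sigma$. Hence $W_{c\lambda}$ embeds everywhere locally, and $c\lambda$ still satisfies (a) and (b).
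\end{proof}

\begin{proposition}\label{P:finite}
Suppose that $V$ has finite height. After rescaling $h$ and enlarging $L$, there is a CM point $y$ and an isometry of $\varphi$-modules $D\simeq D(V_y)$ that sends $h$ to $h_0$.
\end{proposition}
\begin{proof}
The vector $h$ is fixed by $\varphi$, so it lies in $I^\perp$ and its image $\bar h$ lies in $Z_1$. The space $W'$ of Lemma~\ref{L:lambda} has signature $(1,21-2d)$. By weak approximation it contains a vector $h_0$ with $h_0^2>0$ and $h_0^2\in h^2\,\Q_p^{\times2}$. Rescale $h$ so that $h^2=h_0^2$. By Witt's theorem there is an isometry $Z_1\simeq W'_p$ sending $\bar h$ to $h_0$.

Let $y$ be the CM point defined by $W_\lambda\subset h_0^\perp$ and $\varepsilon$, and let $\pi$ be as in Lemma~\ref{L:CM}. When we enlarge $L$ we keep $F$ fixed and replace $\alpha$ by the corresponding power. Each $D(F'_w)$ is isoclinic and satisfies $t_N=t_H$. Hence $\pi$ is a unit outside $\{v,\bar v\}$ and has valuation $-f/r$ at $v$ and $f/r$ at $\bar v$. The same is true of $\alpha$. Thus $\pi/\alpha$ is a unit all of whose conjugates have absolute value $1$. It is a root of unity, and after enlarging $L$ we have $\pi=\alpha$.

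By Lemma~\ref{L:lambda}(b), the unramified quadratic representations $Z$ and $W'_p\oplus F_u^{\,e}$ are now isometric. This matches the parts of slope zero and sends $h$ to $h_0$. On both $D^-$ and $D(F'_v)$ the operator $\Phi$ is semisimple, with the characteristic polynomial of $\alpha$ acting on $F'_v$ over $\Q_p$. These modules are isomorphic by Lemma~\ref{L:isocrystal}. On the parts of positive slope we use the contragredient isomorphism.
\end{proof}

\subsection{Supersingular}

\begin{proposition}\label{P:supersingular}
Suppose that $V$ is supersingular. Then $\Phi=1$ for $L$ large, and the conclusion of Proposition~\ref{P:finite} holds.
\end{proposition}
\begin{proof}
The eigenvalues of $\Phi$ are algebraic integers whose conjugates have absolute value $1$, and $\Phi$ is semisimple, so it has finite order.

Let $F'$ be an imaginary quadratic field in which $p$ does not split. The positive definite plane $W_1$ embeds in $\Lambda_\Q$, with complement of signature $(1,19)$. As above, we rescale $h$ and choose $h_0$ in this complement with $h_0^2=h^2$ and $h_0^2>0$. Let $y$ be the resulting CM point. Since $v=\bar v$, the element $\pi$ of Lemma~\ref{L:CM} is a unit, hence a root of unity. For $L$ large we thus have $\Phi=1$ on both $D$ and $D(V_y)$.

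By Witt's theorem we may identify $(V,h)$ with $(\Lambda_p,h_0)$. For $L$ large, $V$ is then given by a crystalline homomorphism $\rho:G_L\to G(\Q_p)$ with the same Hodge cocharacter $\mu$ as $\rho_y$. The $G$-isocrystals over $\overline{\F}_p$ of $\rho$ and $\rho_y$ both belong to the Kottwitz set $B(G,\mu^{-1})$; see~\cite[\S3.5]{CS}. Both are basic, and this set has a single basic element, so they are isomorphic. Their spaces of $\varphi$-invariants are therefore isometric over $\Q_p$. As $\Phi=1$, these invariants are defined over $L_0$ and span the two modules, which gives the required isometry.
\end{proof}

\section{Representations of types II and III}\label{S:degenerate}

\subsection{The isotropic subrepresentation}
The proof of the following lemma is the Serre--Tate argument used for elliptic curves in~\cite{Vol01,CF}. No descent is needed, since we may enlarge $L$.

\begin{lemma}\label{L:elliptic}
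If $V$ is of type II, then for $L$ large there is an elliptic curve $E/L$ with good reduction such that $I\simeq V_p(E)$.
\end{lemma}
\begin{proof}
The module $D(I^\vee)\simeq D_1$ has $N=0$ and filtration jumps $0,1$. Its slopes are $\{0,1\}$ or $\{\frac12,\frac12\}$, so the characteristic polynomial of $\Phi$ lies in $\Z[x]$; its roots have absolute value $\sqrt q$. In the first case it is $x^2-ax+q$ with $p\nmid a$ and $|a|\leq2\sqrt q$. In the second case its roots are $\sqrt q$ times roots of unity, and we may assume that $q$ is a square and that it is $(x-\sqrt q)^2$. In both cases, by Deuring's theorem, it is the Frobenius polynomial of an elliptic curve $\bar E/\F_q$.

By~\cite{Kis}, the crystalline representation $I$ is the rational Tate module of a $p$-divisible group $\mathcal G$ over $\cO_L$. The rational Dieudonn\'e module of $\mathcal G_{\F_q}$ is $D(I^\vee)$, so Lemma~\ref{L:isocrystal} gives an isogeny $\bar E[p^\infty]\to\mathcal G_{\F_q}$. Dividing $\bar E$ by the kernel makes it an isomorphism. The Serre--Tate theorem then lifts $\bar E$ to an elliptic curve over $\cO_L$ with $p$-divisible group $\mathcal G$.
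\end{proof}

\subsection{A normal form}\label{SS:normal}
Rescale $h$ and choose $h_0\in\Lambda_\Q$ with $h_0^2=h^2$ and $h_0^2>0$. By Meyer's theorem, $M=h_0^\perp$ contains a totally isotropic rational subspace $J$ with $\dim J=\dim I$. Put $M_0=J^\perp/J$, the complement being taken in $M$, and
$$P=\{g\in G: gJ=J,\ g=1\text{ on }M_0\}=R\rtimes\GL(J),$$
where $R$ is the unipotent radical. Let $U$ be the centre of $R$. Then
\begin{itemize}
\item in type II, $U=\bigwedge^2J$ and $R/U=J\otimes M_0$;
\item in type III, $U=R=J\otimes M_0$.
\end{itemize}
The subspace $J$ defines a weight filtration on $H$ with graded pieces in degrees $0,-1,-2$. We identify $P$ with its lift to $\tG$ that acts trivially on $\operatorname{gr}_0H$. Fix a connected component of $\cD$. Through the polarization, the elements of $U$ define symmetric forms on $\operatorname{gr}_0H$, and the positive definite ones make up a nonempty open cone in $U(\mathbb R)$. We write $U^+$ for the set of its rational points. See~\cite{HM,MP} for these facts.

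In type II we choose an isomorphism $J\simeq H_1(E(\C),\Q)$ with the orientation given by our component, so that $J_p=V_p(E)\simeq I$. In type III we choose any isomorphism $J_p\simeq I$. By Witt's theorem it extends to an isometry $\Lambda_p\simeq V$ sending $h_0$ to $h$. By Lemma~\ref{L:types}, $V$ is then given by a homomorphism of the following kind.

\begin{defn}
A semistable homomorphism $\rho:G_L\to P(\Q_p)$ is \emph{standard} if its projection to $\GL(J_p)$ is the representation $V_p(E)$ in type II, or the cyclotomic character in type III.
\end{defn}

Let $\rho$ be standard. Its monodromy operator is an element of $D(\Lie P_{\Q_p})$ on which $\varphi$ acts as $p^{-1}$. The Lie algebras of $\GL(J)$, $R/U$ and $U$ have weights $0,-1,-2$, and $G_L$ acts on $U(\Q_p)$ by the cyclotomic character. The monodromy operator therefore defines an element
$$n(\rho)\in U(\Q_p).$$
Write $\kappa$ for Kummer cocycles, and extend $v_p$ linearly to $H^1(G_L,\Q_p(1))=\widehat{L^\times}\otimes\Q_p$. We normalize $N$ so that the extension of $\Q_p$ by $\Q_p(1)$ with class $a$ has monodromy $v_p(a)$. Then $n(\rho)$ does not depend on $L$. By functoriality,
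\begin{equation}\label{E:n}
n(g\rho g^{-1})=g\,n(\rho)\,g^{-1},\qquad n(a\rho)=n(\rho)+v_p(a).
\end{equation}
Here $g\in G(\Q_p)$ stabilizes $J_p$ and acts on it by a scalar, and $a$ is a cocycle with values in $U(\Q_p)$. For the second formula one applies functoriality to the multiplication map $(U\rtimes\mathbb G_m)\times_{\mathbb G_m}P\to P$.

\begin{proposition}\label{P:normal}
If $N\neq0$, then for $L$ large $V$ is given by a standard homomorphism $\rho$ with $n(\rho)\in U^+$.
\end{proposition}
\begin{proof}
By weak approximation $U^+$ is dense in $U(\Q_p)$. By~\eqref{E:n}, it suffices to show that $n(\rho)$ has an open orbit under the subgroup $\Q_p^\times\times\SO(M_{0,p})$ of a Levi factor of the stabilizer of $J_p$.

In type II, $U$ is a line, $n(\rho)\neq0$, and $z\in\Q_p^\times$ acts by $z^2$. In type III, write $n(\rho)=j\otimes m$. Its square acts on $M_p$ as $x\mapsto-m^2(x,j)j$, so $N^2\neq0$ means that $m^2\neq0$. By Witt's theorem, the orbit consists of all $j\otimes m'$ with $m'^2\in m^2\,\Q_p^{\times2}$.
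\end{proof}

\section{Construction of surfaces}

By Lemma~\ref{L:period}, it remains to realize the representations of \S4 and \S5 by period points.

\subsection{Changing the filtration}
Let $\cK=\cK^p\cK_p\subset\tG(\mathbb A_f)$ be a neat compact open subgroup. Let $\Sh^\circ_\cK$ be the good reduction locus of the Shimura variety of $(\tG,\cD)$ over $\Q_p$, regarded as a diamond. Let $\Gr$ be the minuscule cell of the $B_{dR}^+$-affine Grassmannian that receives the Hodge--Tate period map, and let $\Bun_{\tG}$ be the stack of $\tG$-bundles on the Fargues--Fontaine curve. We use the following result, which is~\cite[Theorem I]{DHKZ} divided by the action of $\cK_p$.

\begin{theorem}[Daniels--van Hoften--Kim--Zhang]\label{T:Igusa}
There is a v-stack $\Igs$ over $\Bun_{\tG}$ and an isomorphism
$$\Sh^\circ_\cK\simeq\Igs\times_{\Bun_{\tG}}[\Gr/\cK_p]$$
whose second component is the Hodge--Tate period map. Here $\Gr\to\Bun_{\tG}$ is the map that modifies the trivial bundle.
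\end{theorem}

We also use the following facts about the Fargues--Fontaine curve of $\C_p^\flat$, on which $G_L$ acts with a fixed point $\infty$. A de Rham homomorphism $\rho$ with values in a reductive group defines an equivariant structure $\rho\otimes\cO$ on the trivial bundle. Let $\cE(\rho)$ be its modification at $\infty$ along the lattice $D_{dR}(\rho)\otimes B^+_{dR}$.
\begin{itemize}
\item For a point $y\in\Sh^\circ_\cK(L)$, the period map gives the pair formed by $\tilde\rho_y$ and this lattice~\cite{CS}. The image of $y$ in $\Bun_{\tG}(\operatorname{Spd}L)$ is thus $\cE(\tilde\rho_y)$.
\item If $\rho$ is crystalline, then $\cE(\rho)$ is the equivariant bundle attached to the $\varphi$-module $D(\rho)$, compatibly with tensor products~\cite[Chapter 10]{FF}. It does not depend on the filtration.
\item A semistable bundle is determined up to isomorphism by its Kottwitz invariant~\cite{Far}, and a modification changes this invariant by an amount that depends only on its type~\cite[\S3.5]{CS}.
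\end{itemize}

\begin{proposition}\label{P:transfer}
If $N=0$, then $V\sim V_{y'}$ for some period point $y'$.
\end{proposition}
\begin{proof}
Let $y$ be the CM point given by Proposition~\ref{P:finite} or~\ref{P:supersingular}. For $L$ large it defines a point of $\Sh^\circ_\cK(L)$. Identify $(V,h)$ with $(\Lambda_p,h_0)$, so that $V$ is given by a crystalline homomorphism $\rho:G_L\to G(\Q_p)$. The quadratic $\varphi$-modules of $\rho$ and $\rho_y$ on $M_p$ are isometric. Since $\dim M$ is odd, changing the sign if necessary gives an isometry of determinant $1$. We obtain an isomorphism of equivariant $G$-bundles $\cE(\rho)\simeq\cE(\rho_y)$.

Thus $\rho\otimes\cO$ is an equivariant modification of $\cE(\rho_y)$ at $\infty$. By (i), it has the same type as the modification $\rho_y\otimes\cO$. This type is minuscule and $\tG\to G$ is a central extension. Hence the modifications of this type of $\cE(\rho_y)$, and the modifications of $\cE(\tilde\rho_y)$ of the type of $\tilde\rho_y\otimes\cO$, are parametrized by the same flag variety. So $\rho\otimes\cO$ lifts uniquely to a modification $\cE'$ of $\cE(\tilde\rho_y)$ of the latter type, defined over $\operatorname{Spd}L$.

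The $\tG$-bundle $\cE'$ is semistable, because the associated $G$-bundle is geometrically trivial. It has the same Kottwitz invariant as $\tilde\rho_y\otimes\cO$, so it is geometrically trivial too. Therefore $\cE'=\tilde\rho\otimes\cO$ for a continuous homomorphism $\tilde\rho:G_L\to\tG(\Q_p)$ that lifts a conjugate of $\rho$. Enlarge $L$ so that $\tilde\rho$ has image in $\cK_p$.

The modification from $\cE'$ to $\cE(\tilde\rho_y)$ is now a point of $[\Gr/\cK_p]$ over $\operatorname{Spd}L$, and its image in $\Bun_{\tG}$ is that of $y$. By Theorem~\ref{T:Igusa}, this point and the image of $y$ in $\Igs$ define a map $\operatorname{Spd}L\to\Sh^\circ_\cK$ over $\operatorname{Spd}\Q_p$. Such a map is a $G_L$-invariant $\C_p$-point, hence an $L$-point. Its $p$-adic representation is $\tilde\rho$. Writing it as a complex point $[y',g]$, we see that $\tilde\rho_{y'}$ is conjugate to $\tilde\rho$ for $L$ large.
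\end{proof}

\subsection{Points near the boundary}
We keep the notation of \S\ref{SS:normal}. Attached to $J$ there is a mixed Shimura datum $(P,\cD_P)$, and we work in the component of $\cD_P$ that contains our component of $\cD$. A point $\xi\in\cD_P$ is a mixed Hodge structure on $H$ and defines a polarized $1$-motive $\mathsf M_\xi$. For $L$ large, $G_L$ acts on its rational Tate module $H_p$ through a homomorphism $\rho_\xi:G_L\to P(\Q_p)$. We use the following properties; see~\cite{Pink,MP,HM} for the first, \cite{Ray,CI} for the second, and~\cite[Chapters III and IV]{FC} and~\cite{Lan} for the third.

\begin{enumerate}[(B1)]
\item At a neat level adapted to $P=R\rtimes\GL(J)$, the mixed Shimura variety is a torsor under a split torus $S$ whose cocharacter group is a lattice in $U(\Q)$. In type III its base is finite. In type II its base is an abelian scheme over a modular curve, whose fibre $B$ at $E$ has $V_p(B)=V_p(E)\otimes M_0$. The change of level maps respect the group laws. Consequently $\rho_{s\xi}=\kappa(s)\rho_\xi$ for $s\in S(L)$, up to conjugation by $U(\Q_p)$. The projection of $\rho_\xi$ to $\GL(J_p)$ is cyclotomic in type III. In type II, if $\xi$ lies above $b\in B(L)$, this projection is $V_p(E)$ and the class of $\rho_\xi$ in $H^1(G_L,(R/U)(\Q_p))$ is $\kappa(b)$.

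\item For such $\xi$, the abelian part of $\mathsf M_\xi$ is zero or isogenous to a power of $E$, so it has potentially good reduction. Then $\rho_\xi$ is semistable for $L$ large, and its monodromy is the valuation of the period pairing of $\mathsf M_\xi$. In particular $\rho_\xi$ is standard and $n(\rho_\xi)\in U(\Q)$.

\item Mumford's construction attaches a polarized abelian variety to a polarized $1$-motive whose period pairing is positive with respect to an ideal of definition of a complete normal noetherian domain, over which its semiabelian part extends. It identifies their torsion points and commutes with base change. Over $\C[[t]]$ it gives the expansion at $t=0$ of the complex uniformization.
\end{enumerate}

\begin{lemma}\label{L:motive}
Let $\rho$ be standard with $n(\rho)\in U(\Q)$. For $L$ large, $\rho$ is conjugate under $R(\Q_p)$ to some $\rho_\xi$, with $\xi$ lying above $E$ in type II.
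\end{lemma}
\begin{proof}
In type II, the class of $\rho$ in $H^1(G_L,V_p(B))$ is that of the extension
$$0\longrightarrow J_p\longrightarrow J_p^\perp\longrightarrow M_{0,p}\longrightarrow0,$$
which is de Rham. By~\cite[Example 3.11]{BK}, the de Rham classes form the image of $B(L)\otimes\Q$ under $\kappa$. After enlarging $L$, the class is thus $\kappa(b)$ for some $b\in B(L)$, and we choose $\xi$ above $b$. In type III we choose any $\xi$.

After conjugating by an element of $R(\Q_p)$, which does not change $n(\rho)$, we have $\rho=a\rho_\xi$ for a cocycle $a$ with values in $U(\Q_p)$. By~\eqref{E:n} and (B2),
$$v_p(a)=n(\rho)-n(\rho_\xi)\in U(\Q).$$
The elements of $\widehat{L^\times}\otimes\Q_p$ of rational valuation form the image of $L^\times\otimes\Q$. After enlarging $L$, the class of $a$ is therefore $\kappa(s)$ for some $s\in S(L)$, and $\rho$ is conjugate to $\rho_{s\xi}$.
\end{proof}

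The next lemma is a pointwise form of the description of the boundary in~\cite{MP}. We give the argument because we need it at all levels at once.

\begin{lemma}\label{L:uniformization}
Let $\xi$ be as in {\rm(B2)}, with $n(\rho_\xi)\in U^+$. For $L$ large, $\rho_\xi$ is conjugate under $\tG(\Q_p)$ to $\tilde\rho_y$ for some $y\in\cD$.
\end{lemma}
\begin{proof}
By (B2), the period pairing of $\mathsf M_\xi$ is positive. So (B3), applied over $\cO_L$, gives a polarized abelian variety $A/L$ with the same Tate modules as $\mathsf M_\xi$. Their identification with $H\otimes\mathbb A_f$ makes $A$ a point $x=(x_m)$ of the tower of Siegel modular varieties $\mathcal A_m$ of level $m\geq3$. The Shimura variety of $(\tG,\cD)$ at the induced level is finite over $\mathcal A_m$. Let $Y_m\subset\mathcal A_m$ be its image, which is closed.

We claim that $x_m\in Y_m$. Choose a cocharacter $\nu\in U^+$ of the torus $S$ at a level fine enough to carry level $m$ structures. After enlarging $L$, choose $t_0\in\cO_L$ of positive valuation so small that $\xi'=\nu(t_0)^{-1}\xi$ still has monodromy in $U^+$. The $1$-motives $\mathsf M_{\nu(t)\xi'}$ form a family over $L[t,t^{-1}]$ with level $m$ structure. Its semiabelian part is constant and extends over $\cO_L$, and its period pairing is positive with respect to the ideal $(t)$ of $\cO_L[[t]]$. By (B3) we obtain a morphism
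$$\gamma:\operatorname{Spec}\cO_L[[t]][1/pt]\longrightarrow\mathcal A_m$$
whose value at $t=t_0$ is $x_m$. For small complex $t\neq0$, the point $\nu(t)\xi'$ lies in the image of the open subset $\cD$ of $\cD_P$, because $\nu\in U^+$. Its complex uniformization is then a point of $Y_m$. By (B3), the restriction of $\gamma$ to $\operatorname{Spec}\C((t))$ factors through $Y_m$. Since $\cO_L[[t]][1/pt]\to\C((t))$ is injective, $\gamma$ itself factors through $Y_m$. This proves the claim.

The preimages of the $x_m$ are thus finite and nonempty, so their inverse limit is nonempty. Hence $x$ is the image of a point $[y,g]$ of the Shimura variety of $(\tG,\cD)$ at infinite level. This means that there is a quasi-isogeny from $A$ to $A_y$ that induces $g_p\in\tG(\Q_p)$ on $H_p$. It is defined over some $L$, and there it conjugates $\rho_\xi$ into $\tilde\rho_y$.
\end{proof}

\subsection{Proof of the main theorem}

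\begin{proof}[Proof of Theorem~\ref{T:main}]
The conditions are necessary by Proposition~\ref{P:necessary}. Conversely, suppose that $V$ satisfies ${\bf(K)}$ over some $L$. If $N=0$, then $V\sim V_y$ for a period point $y$ by Proposition~\ref{P:transfer}. If $N\neq0$, then by Proposition~\ref{P:normal} it is given by a standard $\rho$ with $n(\rho)\in U^+$. Lemma~\ref{L:motive} conjugates $\rho$ to some $\rho_\xi$ with the same monodromy, and Lemma~\ref{L:uniformization} again gives $V\sim V_y$. In both cases, Lemma~\ref{L:period} provides a K3 surface $X$ over a finite extension of $K$ with $T_p(X)\simeq T$.

The entries of Table~\ref{Ta:main} are given by Proposition~\ref{P:supersingular} and Lemmas~\ref{L:sub}, \ref{L:types}, \ref{L:poly} and~\ref{L:elliptic}.
\end{proof}

\begin{remark}\label{R:extension}
One cannot take $K'=K$ in general. Let $X/K$ be a K3 surface, with $K$ so large that every vector of $T_p(X)$ with finite orbit is fixed. The twist of $T_p(X)$ by a nontrivial quadratic character satisfies the conditions of the theorem over a suitable $L$. It has no nonzero $G_K$-invariant vector, whereas the cohomology of a K3 surface over $K$ contains an invariant ample class.
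\end{remark}

\end{document}
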